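\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\xic}{\xi_{\mathrm{crit}}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\depth}{depth}

\title{The H\"older equivalence problem for subcritical and critical\\ Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
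\maketitle

\begin{abstract}
For $\gamma\in(0,2]$, the \emph{Liouville quantum gravity (LQG)} metric is a random metric on the plane which has the Euclidean topology and dimension $d_\gamma>2$. Its conformal parametrization is H\"older continuous with a small exponent if $\gamma<2$, and is not H\"older continuous if $\gamma=2$.

We find the best exponent over all parametrizations. Let $\gamma\in[0,2)$ and $\gamma'\in[0,2]$, with $0$ standing for the Euclidean metric. Almost surely, the supremum of the H\"older exponents of homeomorphisms from a $\gamma$-LQG surface onto a $\gamma'$-LQG surface is $\min\{1,d_\gamma/d_{\gamma'}\}$. In particular, critical LQG has H\"older parametrizations of every order less than $\xic\approx0.41$.

The same formula holds, with the upper Minkowski dimension in place of $d_{\gamma'}$, for every target surface whose points are surrounded by small loops of controlled length. We also compute the upper Minkowski dimension of critical LQG.
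\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Liouville quantum gravity and H\"older equivalence}

Let $h$ be a whole-plane Gaussian free field (GFF) and write $h_r(z)$ for its average on the circle of radius $r$ about $z$, with $h_1(0)=0$. For $\gamma\in(0,2]$, the \emph{$\gamma$-Liouville quantum gravity (LQG) metric} $D_h$ is the rescaled limit of the metrics in which length is weighted by $e^{\xi h}$, with $h$ mollified. It was constructed in \cite{dddf,gm-uniq} for $\gamma<2$ and in \cite{dg-uniq} for $\gamma=2$. The parameters are related by
\[
 \xi=\gamma/d_\gamma,\qquad Q=2/\gamma+\gamma/2 .
\]
For $\gamma<2$, the number $d_\gamma>2$ is the Hausdorff dimension of $D_h$ \cite{gp} and also its Minkowski dimension \cite{afs}. For $\gamma=2$ we have $\xi=\xic\approx0.41$, and we set $d_2:=2/\xic$. In all of these cases $D_h$ induces the Euclidean topology; for $\gamma=2$ this is the main theorem of \cite{dg-crit}.

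It is natural to ask how regular a homeomorphism between two such spaces can be. For homeomorphic metric spaces $X$ and $Y$, put
\[
 \alpha(X,Y):=\sup\{\alpha\ge0:\text{there is a locally $\alpha$-H\"older homeomorphism from $X$ onto $Y$}\}.
\]
The problem of computing this number when $X$ is Euclidean is Gromov's \emph{H\"older equivalence problem}, which he posed for Carnot--Carath\'eodory spaces \cite{gromov}.

As far as we know, the only lower bounds for LQG in the literature come from the conformal parametrization, i.e., from the identity map of $\C$. For $\gamma<2$, its optimal H\"older exponent from the Euclidean metric to $D_h$ is $\xi(Q-2)$, and in the other direction it is $(\xi(Q+2))^{-1}$ \cite[Theorem 1.7]{dfgps}. The first of these is about $0.017$ when $\gamma=\sqrt{8/3}$ and tends to zero as $\gamma\to2$. At $\gamma=2$ the modulus of continuity of the identity is only logarithmic \cite{dg-crit}, so it gives no positive lower bound.

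The upper bound given by dimension is much larger, and for other random spaces it need not be sharp. Budzinski and S\'enizergues \cite{bs} proved that $\alpha(X,Y)<1$ for two independent Brownian trees, even though these have the same dimension. In this paper we show that for LQG the dimension bound is sharp.

\subsection{Surfaces with short loops}

By a \emph{$\gamma$-LQG surface} we mean either $(\C,D_h)$ with $\gamma\in(0,2]$, or the unit area quantum sphere of \cite{dms} with its LQG metric, with $\gamma\in(0,2)$. A $0$-LQG surface is the Euclidean plane or the round sphere, and $d_0:=2$.

We will use only one geometric property of the target of our homeomorphisms.

\begin{defn}\label{def-loops}
A \emph{surface with short loops} is a length space $(Y,D_Y)$, homeomorphic to the plane or the sphere, for which there is a constant $C_0\geq 1$ with the following property. Each $y\in Y$ lies in the interior of closed topological disks $V$ of arbitrarily small diameter such that
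\[
 \len(\bdy V)\le C_0\,D_Y(y,\bdy V).
\]
\end{defn}

The disks need only exist at some sequence of scales, which may depend on $y$. We write $\dim Y$ for the supremum of the upper Minkowski dimensions of the compact subsets of $Y$. For a surface, $\dim Y\ge2$.

\subsection{Main results}

Our first theorem solves the H\"older equivalence problem for LQG.

\begin{thm}\label{thm-main}
Let $\gamma\in[0,2)$ and $\gamma'\in[0,2]$. Let $X$ be a $\gamma$-LQG surface and let $Y$ be a $\gamma'$-LQG surface of the same topological type, coupled in any way. Almost surely,
\[
 \alpha(X,Y)=\min\{1,d_\gamma/d_{\gamma'}\}.
\]
\end{thm}

Taking $\gamma=0$ and $\gamma'=2$ shows that critical LQG is the image of the Euclidean plane under a locally $\alpha$-H\"older homeomorphism for every $\alpha<\xic$. When $d_\gamma\ge d_{\gamma'}$, every exponent less than $1$ is possible. The Brownian sphere is the case $\gamma=\sqrt{8/3}$, $d_\gamma=4$ \cite{ms,gm-uniq}.

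Theorem~\ref{thm-main} follows from the next two results. The first concerns general targets. For $\gamma=0$ it is a deterministic statement, which says that $\alpha(X,Y)=2/\dim Y$.

\begin{thm}\label{thm-general}
Let $\gamma\in[0,2)$ and let $X$ be a $\gamma$-LQG surface. Almost surely, for every surface $Y$ with short loops which is homeomorphic to $X$ and has $\dim Y<\infty$,
\[
 \alpha(X,Y)=\min\{1,d_\gamma/\dim Y\}.
\]
\end{thm}

\begin{thm}\label{thm-target}
Let $\gamma\in(0,2]$ and let $Y$ be a $\gamma$-LQG surface. Almost surely, $Y$ has short loops and $\dim Y=d_\gamma$.
\end{thm}

The short loop property is a quick consequence of a standard estimate, and the value of $\dim Y$ is known for $\gamma<2$ \cite{afs}. The new part of Theorem~\ref{thm-target} is the dimension for $\gamma=2$.

\begin{remark}
We do not decide whether the supremum in $\alpha(X,Y)$ is attained, and we obtain no H\"older bound for the inverses of our homeomorphisms. Critical LQG is treated only as a target.
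\end{remark}

\section{Preliminaries}

\subsection{Notational conventions}

We write $B_r(z)$ for a Euclidean ball and $\A_{r,s}(z)$ for the Euclidean annulus with radii $r<s$. The distance \emph{across} an annulus is the distance between its boundary components. The distance \emph{around} it is the infimum of the lengths of the loops in it which separate these components. We set
\[
 \sigma_r(z):=r^{\xi Q}e^{\xi h_r(z)} .
\]
The side length of a square or segment $S$ is $|S|$. A \emph{dyadic segment} is a side of a dyadic square. A \emph{disk} is a closed topological disk. A \emph{crosscut} of a disk is a simple arc in it which meets the boundary exactly in its two endpoints. We use the Schoenflies theorem freely, in particular to extend a homeomorphism between the boundaries of two disks to their interiors.

\subsection{Estimates for the GFF and the LQG metric}

Let $\gamma\in(0,2]$. The metric $D_h$ is a length metric which is locally determined by $h$ and translation covariant. Adding a continuous function $g$ to $h$ multiplies length elements by $e^{\xi g}$ (\emph{Weyl scaling}). We quote three further facts.

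\begin{enumerate}[(F1)]
\item For a fixed annulus $A$, the $D_h$-distances across and around $rA+z$, divided by $\sigma_r(z)$, have finite moments of all positive and negative orders, uniformly in $r$ and $z$. For distances between continua within an open set, this is \cite[Proposition 3.1]{dfgps} and \cite[Proposition 1.8]{pfeffer}; loops are obtained by joining finitely many such crossings. At $\gamma=2$, the fact that the scaling constants can be taken to be $r^{\xi Q}$ is \cite[Theorem 1.9]{dg-compare}.

\item \cite[Lemma 3.1]{gm-local} For each $A>0$ there are $p<1$ and $C>0$ with the following property. Suppose that each event $E_r$ has probability at least $p$ and is determined by $h|_{\A_{r/2,4r}(z)}$ modulo additive constant. Given $k$ radii whose consecutive ratios are at least $10$, the probability that none of the corresponding events occurs is at most $Ce^{-Ak}$.

\item \cite{hmp} Let $\mathring h$ be a zero-boundary GFF on $B_1(0)$ and let $b\in(0,2)$. Almost surely, the set of $z$ with $\mathring h_t(z)/\log t^{-1}\to b$ as $t\to0$ has Hausdorff dimension $2-b^2/2$.
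\end{enumerate}

By countable stability of Hausdorff dimension, (F3) has the following consequence. For each $\ep>0$, a.s.\ there is $u<1$ such that for all small $t$,
\begin{equation}\label{eq-thick}
 \text{$B_u(0)$ contains $t^{-2+b^2/2+\ep}$ points, $t$-separated, at which $\mathring h_t\ge(b-\ep)\log t^{-1}$.}
\end{equation}

\begin{lem}\label{lem-uniform}
Almost surely, the following hold as $r\to0$, uniformly for $z$ in compact sets.
\begin{enumerate}[(i)]
\item For each $\eta\in(0,1/2)$, we have $|h_r(z)-h_{r'}(z')|\le C\sqrt\eta\log r^{-1}$ whenever $|z-z'|\le r^{1-\eta}$ and $r^{1+\eta}\le r'\le r^{1-\eta}$. Here $C$ is universal.
\item $|h_r(z)|\le(2+o(1))\log r^{-1}$.
\item For each $L>1$, the distances across and around $\A_{r,Lr}(z)$ are both $r^{o(1)}\sigma_r(z)$.
\end{enumerate}
\end{lem}
\begin{proof}
The difference in (i) is a centered Gaussian of variance $O(\eta\log r^{-1})$. A union bound and Borel--Cantelli give (i) on nets of polynomial size, and the modulus of continuity in \cite[Proposition 2.1]{hmp} removes the nets. Next, (ii) holds for dyadic $r$ and $z\in r\Z^2$ by a union bound, and hence in general by (i). For (iii), every $\A_{r,Lr}(z)$ is nested between a thinner and a thicker annulus from a family with $O(r^{-2})$ members per dyadic scale in a given compact set, and with finitely many shapes. Apply (F1) and Borel--Cantelli to this family, then use (i).
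\end{proof}

\subsection{Drawings of planar graphs}

We need Floater's form \cite[Theorem 4.1]{floater} of Tutte's embedding theorem \cite{tutte}.

\begin{lem}[\cite{floater}]\label{lem-tutte}
Consider a simplicial triangulation of a disk in which no interior edge joins two boundary vertices. Let $\Phi$ be a map to the plane which is affine on each triangle and takes the boundary homeomorphically onto the boundary of a convex polygon. Suppose that $\Phi$ sends each interior vertex to a convex combination, with positive weights, of the images of its neighbors. Then $\Phi$ is a homeomorphism onto the polygon.
\end{lem}

The next lemma is a variant of the theorem of Pach and Wenger \cite{pw} on drawings with prescribed vertex positions.

\begin{lem}\label{lem-draw}
There is a universal integer $A_0$ with the following property. Divide a square $S$ into an $M\times M$ grid, and let $S_1,\dots,S_n$ be disjoint closed grid squares in its interior. Let $G\supset\bdy S$ be a $3$-regular graph embedded in $S$ which divides it into $n$ disks. Suppose that the vertices of $G$ on $\bdy S$ are grid points other than the corners. Then some orientation-preserving homeomorphism of $S$ fixes these vertices and carries $G$ into the $M^{A_0}\times M^{A_0}$ grid, in such a way that each face contains exactly one $S_i$ in its interior.
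\end{lem}
\begin{proof}
We redraw $G$ several times, keeping the number of straight segments polynomial in $n\le M^2$.

Triangulate the faces and apply Lemma~\ref{lem-tutte} to get a drawing with $O(n)$ segments. Pick a generic point in each face and a generic point in each $S_i$. A matching between these two sets of least total length consists of disjoint segments. Push the edges which cross each matching segment along it, past its endpoint in $S_i$. This adds $O(1)$ segments per crossing, and now each face contains one of the points chosen in the $S_i$'s. For each $i$, apply a piecewise linear homeomorphism with $O(1)$ pieces, supported near $S_i$, which takes a small square around that point onto $S_i$. Each face now contains one $S_i$ in its interior.

We next make the drawing rectilinear. Insert a short vertical segment at each bend, at each interior vertex, and at each vertex on the top or bottom side, so that slanted segments share endpoints only with vertical ones. Cut $S$ by the vertical lines through all endpoints of segments and all corners of the $S_i$'s. Each slab is crossed by disjoint segments, among which we count the horizontal sides of the $S_i$'s. Replace each slanted segment by a horizontal--vertical--horizontal path with the same endpoints. These paths are disjoint if higher rising segments turn earlier and higher falling segments turn later.

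Finally, reparametrize each axis increasingly, fixing the coordinates of the $M\times M$ grid, so that the polynomially many coordinates which occur in the drawing move to the finer grid.
\end{proof}

\section{Proofs}

\subsection{Outline of the proof}

We build the homeomorphism by successive refinement. At each stage, the source is tiled by dyadic squares. Each square $S$ is mapped onto a disk whose perimeter and diameter are at most a budget $w(S)$, which is roughly a power of the LQG size of $S$.

To refine, we cut the image of $S$ into about $K^d$ disks of size $w(S)/K$, where $d$ is slightly larger than $\dim Y$. Almost all of each disk is assigned to a small \emph{core} square in $S$, chosen at a thick point of the field. The rest of $S$ is mapped close to the one-dimensional skeleton of the decomposition. The distortion there is large, but it does not accumulate in the cores. Wenger and Young \cite{wy} used a scheme of this kind to construct non-injective H\"older maps into Carnot groups.

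We need an injective map, so the region outside the cores has to be sent onto a thin collar of the skeleton. We tile this region by much smaller squares, all of which must again meet their budgets. This requires many disjoint curves alongside a given one, each longer than it by at most a factor which does not depend on the number of curves. In Section~\ref{sec-cut} we obtain these curves by joining short loops, adapting the argument used to compare metrics in \cite[Section 4]{gm-local} and \cite[Section 3.3]{dg-compare}. The budgets of the small squares vary greatly, and we use Lemma~\ref{lem-tutte} to distribute length among them.

The construction is carried out in Section~\ref{sec-construct}, and is deterministic. Its hypotheses are checked for LQG in Sections~\ref{sec-source} and~\ref{sec-target}.

\subsection{Cutting a surface with short loops}\label{sec-cut}

Let $Y$ be as in Definition~\ref{def-loops} and fix $d>\dim Y$. In this subsection and the next, $C$ denotes a constant which depends only on $C_0$ and $d$ and may change from line to line.

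\begin{lem}\label{lem-crosscut}
Let $R\subset Y$ be a disk and let $P$ be a path in $R$ of length $\ell<\infty$ joining distinct points $x,y\in\bdy R$. Every neighborhood of $P$ contains a crosscut of $R$ from $x$ to $y$ of length at most $(C_0+1)\ell$.
\end{lem}
\begin{proof}
We may assume that $P$ is simple and parametrized by length. Let $\beta_1,\beta_2$ be the components of $\bdy R\setminus\{x,y\}$. For $t\in(0,\ell)$, choose a disk $V_t$ around $P(t)$ as in Definition~\ref{def-loops}. We require that $V_t$ lies in the given neighborhood, meets at most one of $\overline{\beta_1},\overline{\beta_2}$, and has diameter less than $\min\{t,\ell-t\}/2$. With $s_t:=D_Y(P(t),\bdy V_t)$, the path $P$ maps $(t-s_t,t+s_t)$ into the interior of $V_t$. These intervals cover $(0,\ell)$. Pass to a locally finite subcover of multiplicity at most two. The remaining disks accumulate only at $x$ and $y$, and
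\[
 \sum\len(\bdy V_t)\le C_0\sum s_t\le C_0\ell .
\]

Let $W_i$ be the union of the interiors of the remaining disks which meet $\beta_i$. Let $U$ be the union of the components of $R\setminus P$ which meet $\beta_1$; none of these meets $\beta_2$. The set $O:=R\cap(U\cup W_1)\setminus\overline{W_2}$ is open in $R$ and contains $\beta_1$. Its closure misses $\beta_2$, since $\overline{W_1}$ misses $\beta_2$ and each point of $\beta_2$ lies either in $W_2$ or in a component of $R\setminus P$ outside $U$.

The boundary of $O$ in $R$ is therefore a compact subset of $P\cup\bigcup\bdy V_t$ which separates $\beta_1$ from $\beta_2$ and meets neither. Since a disk is unicoherent, this boundary contains a continuum which separates $\beta_1$ from $\beta_2$. The continuum must contain $x$ and $y$, and its one-dimensional Hausdorff measure is at most $(C_0+1)\ell$. A continuum of finite such measure is arcwise connected, so it contains the required crosscut.
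\end{proof}

A \emph{cell} is a disk with rectifiable boundary. Fix a cell $R_0$. There is a finite measure $\nu$ on $R_0$ which gives no mass to rectifiable curves and satisfies
\begin{equation}\label{eq-nu}
 \nu(B)\ge\rho^d\quad\text{for each $D_Y$-ball $B\subset R_0$ of radius $\rho$.}
\end{equation}
Indeed, each non-empty open subset of $R_0$ has Hausdorff dimension at least two. By Frostman's lemma it carries a probability measure which vanishes on rectifiable curves. Put such a measure in the $2^{-k}$-ball around each point of a minimal $2^{-k}$-net, give it weight $4^d2^{-kd}$, and sum over $k$. The total mass is finite since $d>\dim Y$.

All cells below lie in $R_0$. Define
\[
 \|R\|:=\max\{\len(\bdy R),\nu(R)^{1/d}\},\qquad \depth(R):=\max_{y\in R}D_Y(y,\bdy R).
\]
By \eqref{eq-nu}, $\depth(R)\le\nu(R)^{1/d}$, so $\diam R\le3\|R\|$. Each point of $R$ is joined to each of its nearest points of $\bdy R$ by a shortest path, and this path stays in $R$.

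The \emph{width} of a straight segment in the cylinder $(\R/\ell\Z)\times[0,1]$ is the length of its horizontal projection. It is essential that the constant in the next lemma does not depend on the number of segments.

\begin{lem}\label{lem-collar}
Let $R$ be a cell and let $\beta:\R/\ell\Z\to\bdy R$ be a $1$-Lipschitz homeomorphism. Let $\delta>0$, and let finitely many straight segments in $(\R/\ell\Z)\times[0,1]$ be given. There is an embedding $F$ of this cylinder into $R$ with $F(\cdot,0)=\beta$, whose image has $\nu$-mass at most $\delta$, such that for each given segment $e$,
\[
 \len F(e)\le C\,\mathrm{width}(e)+\delta .
\]
\end{lem}
\begin{proof}
Choose cyclically ordered points $t_1,\dots,t_k$, with $k\ge3$, which include the first coordinates of all endpoints and crossing points of the segments. By Lemma~\ref{lem-crosscut}, a rectifiable crosscut starts at each $\beta(t_i)$. Short initial pieces of these crosscuts are disjoint. Hence there is an embedding $F_0$ of $(\R/\ell\Z)\times[0,2]$ into $R$ which extends $\beta$ and maps each $\{t_i\}\times[0,2]$ to such a piece. By restricting $F_0$ to small heights and rescaling, we can arrange that these pieces have length at most $\delta'$ and that the image has mass at most $\delta$. Put $F=F_0$ on the bottom circle and on each $\{t_i\}\times[0,1]$.

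In the slab $[t_i,t_{i+1}]\times[0,1]$, the non-vertical segments are ordered by height. We draw those which are not on the bottom circle one at a time, \emph{from top to bottom}. At each step, consider the part of $F_0([t_i,t_{i+1}]\times[0,2])$ which lies below the arcs already drawn. This is a disk, and the images of the endpoints of the next segment lie on its boundary. They are joined along the boundary by going down one side, along $\beta$, and up the other side. This path has length at most $|t_{i+1}-t_i|+2\delta'$. Lemma~\ref{lem-crosscut} gives a crosscut which is at most $C_0+1$ times as long, and we take it as the image of the segment. Extend $F$ to the complementary regions, and take $\delta'$ small in terms of $k$ and $\delta$.
\end{proof}

In particular, by including the top circle among the segments, we see that any cell $R$ contains in its interior a cell of perimeter at most $C\len(\bdy R)$ and of mass arbitrarily close to $\nu(R)$.

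\begin{lem}\label{lem-subdivide}
Let $K\ge1$. A cell $R$ with $\|R\|\le\rho$ can be cut by successive crosscuts into at most $CK^d$ cells $R'$ with $\|R'\|\le\rho/K$. The endpoints of the crosscuts can be chosen to be distinct and to avoid a given finite set.
\end{lem}

Step 1 below is a Besicovitch-type argument, as in \cite{papasoglu}, and Step 2 is a continuum analog of the separator lemma of Lipton and Tarjan \cite{lt}.

\begin{proof}
The endpoints of all the crosscuts that we keep can be moved slightly, which gives the last assertion.

\emph{Step 1: reducing the perimeter.} Suppose that a cell has perimeter $p$ and depth at most $s$. Divide its boundary into four arcs of equal length. By the Poincar\'e--Miranda theorem, some point of the cell is equidistant from the first and third arcs, and also from the second and fourth. The arc nearest to this point and the opposite arc are therefore joined within the cell by a path of length at most $2s$. Lemma~\ref{lem-crosscut} gives a crosscut of length at most $C_1s$, where $C_1:=3(C_0+1)$, which leaves at least a fifth of the boundary on each side.

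Put $C_2:=15C_1$. If $p>C_2s$, both pieces have perimeter in $[3C_1s,13p/15]$ and depth at most $s$. Repeat until all perimeters are at most $C_2s$. A cut does not increase the sum over the pieces of $(\text{perimeter}-2C_1s)$. Hence there are at most $1+p/s$ pieces at the end.

\emph{Step 2: splitting the mass.} We claim that if $\|R\|\le\rho$, then some crosscut of length at most $C\rho$ leaves at least $\nu(R)/4$ on each side.

First observe that a deepest point $y$ of a cell $H$ lies on a crosscut of length at most $C\depth(H)$. Indeed, take a shortest path from $y$ to $\bdy H$ and continue it beyond $y$ to an arbitrary topological crosscut. In one of the two resulting disks, apply Lemma~\ref{lem-crosscut} to the shortest path followed by a short arc of $\bdy H$. Join the arc so obtained to the shortest path at $y$.

Now define $R=H_0\supset H_1\supset\cdots$ as follows. If $\len(\bdy H_k)>C_2\depth(H_k)$, cut $H_k$ once as in Step 1. Otherwise cut it through a deepest point. Let $H_{k+1}$ be the heavier piece. The perimeters stay below $C\rho$.

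We have $\diam H_k\to0$. If the second rule is used only finitely often, this is because the perimeters, and with them the depths, decay geometrically. Otherwise, each deepest point used is at distance at least its depth from all the earlier ones. By compactness the depths, and so the perimeters, tend to zero along these steps. Thus $\nu(H_k)\to0$, and some $H_k$ has mass in $[\nu(R)/3,2\nu(R)/3]$. By Lemma~\ref{lem-collar}, we can replace it by a cell $H$ in the interior of $R$ with nearly the same mass and with perimeter at most $C\rho$.

Take a shortest path $P$ from $H$ to $\bdy R$; its length is at most $\rho$. Together with any disjoint arc from $\bdy H$ to $\bdy R$, it cuts the annulus between them into two disks. Lemma~\ref{lem-crosscut} gives an arc from $\bdy H$ to $\bdy R$ in each of these disks, disjoint from $P$, as close to $P$ as we wish, and of length at most $C\rho$. These two arcs and an arc of $\bdy H$ form a crosscut of $R$. One of its sides is the union of $H$ and a thin strip around $P$. Since $\nu(P)=0$, the claim follows.

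\emph{Step 3: counting.} Choose $L$ with $1+C_2L\le L^d/2$. Consider a cell with $\|R\|\le\rho$. If $\nu(R)\le(\rho/C_2L)^d$, then Step 1 cuts it into at most $1+C_2L$ cells with $\|\cdot\|\le\rho/L$. In general, we can first reduce to this mass by a bounded number of uses of Step 2, and so get at most $C$ such cells. Iterate this procedure. Among the $n_k$ cells of generation $k$, at most $(C_2L^{k+1})^d$ have mass greater than $(\rho/C_2L^{k+1})^d$. Therefore
\[
 n_{k+1}\le(1+C_2L)n_k+CL^{kd},
\]
which gives $n_k\le CL^{kd}$.
\end{proof}

\subsection{Construction of the homeomorphism}\label{sec-construct}

Let $\Sigma$ be the plane or the surface of the unit cube, with the Euclidean distance. In both cases $\Sigma$ is tiled by unit squares. The properties of the source that we need are contained in the following definition.

\begin{defn}\label{def-weight}
A positive function $v(z,r)$, defined for $z\in\Sigma$ and small $r>0$, is a \emph{weight of dimension $d_*$} if there are $a,c>0$ such that the following hold. Each condition is required for all sufficiently small $r$, uniformly for $z$ in compact sets.
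\begin{enumerate}[(W1)]
\item $v(z,r)\le r^c$.
\item For each $\ep>0$ there is $\eta>0$ such that $r^\ep\le v(z',r')/v(z,r)\le r^{-\ep}$ whenever $|z-z'|\le r^{1-\eta}$ and $r^{1+\eta}\le r'\le r^{1-\eta}$.
\item Let $\ep>0$. If finitely many balls $B_{r_i}(z_i)$ with $r_i\le r$ cover a path through $z$ of diameter at least $r$, then $\sum_i r_i^{-\ep}v(z_i,r_i)\ge v(z,r)$.
\item Let $\ep>0$, let $\eta>0$ be rational, and put $M=r^{-\eta}$. Then $B_r(z)$ contains at least $M^{ad_*-\ep}$ points $z_i$ which are $r/M$-separated and satisfy $v(z_i,r/M)\ge M^{-a-\ep}v(z,r)$.
\end{enumerate}
\end{defn}

By (W2), changing $r$ by a bounded factor or $z$ by $O(r)$ changes $v$ by a factor of $r^{o(1)}$. We use this without comment. It shows that the definition is unaffected by bi-Lipschitz changes of coordinates, and by multiplying $v$ by $r^{o(1)}$.

\begin{prop}\label{prop-construct}
Let $Y$ be a surface with short loops which is homeomorphic to $\Sigma$, and let $v$ be a weight of dimension $d_*\ge\dim Y$. For each $\ep>0$ there is a homeomorphism $f:\Sigma\to Y$ such that
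\[
 D_Y(f(z),f(z'))\le|z-z'|^{-\ep}\,v(z,|z-z'|)
\]
whenever $|z-z'|$ is small enough, uniformly for $z$ in compact sets.
\end{prop}

We fix parameters in the following order. Take $0<\lambda<\min\{a,c,\ep/3,1\}$ and put $d:=d_*+\lambda/(2a)$. Let $\eta\in(0,1)$ be as in (W2) with $\lambda$ in place of $\ep$, and put $\kappa:=\eta\lambda/4$. Let $\eta_1\in(0,\eta)$ be rational and as in (W2) with $\kappa/4$ in place of $\ep$. For a dyadic square or segment $S$ with center $z$, write
\[
 v(S):=v(z,|S|),\qquad w(S):=|S|^{-\lambda}v(S).
\]
Until the proof of the proposition, we work in a single unit square and with a single cell $R_0$.

Each small enough dyadic segment $e$ carries a non-atomic probability measure $\tau_e$ of full support such that
\begin{equation}\label{eq-frostman}
 \tau_e(I)\le|I|^{-\kappa/4}v(I)/v(e)\quad\text{for all dyadic $I\subset e$.}
\end{equation}
Indeed, (W3) and the max-flow min-cut theorem on the tree of dyadic segments give a probability measure which satisfies this bound with $\kappa/8$ in place of $\kappa/4$. It has no atoms, by (W1). To get full support, add sufficiently small multiples of the corresponding measures for all dyadic subsegments and normalize.

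\begin{defn}
A dyadic square $S$ is \emph{admissible} for an embedding $f$ if $f(S)$ is a cell with $\|f(S)\|\le w(S)$, and
\begin{equation}\label{eq-tame}
 \len f(I)\le|S|^{-\lambda}|I|^{-\kappa}v(I)
\end{equation}
for every dyadic segment $I\subset\bdy S$.
\end{defn}

Fix a dyadic square $S$ whose side $r$ is small. Choose dyadic numbers
\[
 r_1\in[2r^{1+\eta_1},4r^{1+\eta_1}),\qquad r_2\in[r^{1+\eta},2r^{1+\eta}).
\]
We call the dyadic squares and segments of side $r_1$ \emph{coarse} and those of side $r_2$ \emph{fine}. By the choice of $\eta_1$,
\begin{equation}\label{eq-coarse}
 v(z,s)\ge r^{\kappa/4}v(S)\quad\text{for $z\in S$ and $s\in[r_1/2,r]$.}
\end{equation}
If $\Gamma\subset S$ is a simple path or loop of coarse segments, let $\tau_\Gamma$ be the average of the measures $\tau_e$ over these segments. By \eqref{eq-frostman} and \eqref{eq-coarse}, every dyadic $I\subset\Gamma$ satisfies
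\begin{equation}\label{eq-average}
 w(S)\,\tau_\Gamma(I)\le r^{-\lambda}|I|^{-\kappa/2}v(I).
\end{equation}
So \eqref{eq-tame} holds on $\Gamma$ whenever the length measure of $f|_\Gamma$ is at most $Cw(S)\tau_\Gamma$. Note also that \eqref{eq-tame} for $S$ implies the same inequality for any smaller square in place of $S$.

\begin{lem}\label{lem-annulus}
Let $P',P\subset S$ be disks which are unions of coarse squares, with $P'$ in the interior of $P$. Let $f:P\to R_0$ be an embedding with $\len f(\bdy P)\le\ell\le w(S)$, such that \eqref{eq-tame} holds for all dyadic $I\subset\bdy P$ with $|I|\le r_1$. If $r$ is small enough, then $f$ can be changed in the interior of $P$ so that
\begin{enumerate}[(i)]
\item each fine square of $P$ which is not in $P'$ is admissible;
\item the length measure of $f|_{\bdy P'}$ is at most $C\ell\,\tau_{\bdy P'}$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step 1: boundary values.} Let $m_0$ be the sum of the length measure of $f|_{\bdy P}$ and $(\ell-\len f(\bdy P))\tau_{\bdy P}$. Let $m_1:=\ell\tau_{\bdy P'}$. Both measures have mass $\ell$ and full support. By \eqref{eq-tame} and \eqref{eq-average},
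\begin{equation}\label{eq-mass}
 m_i(I)\le2r^{-\lambda-2\kappa}v(I)\quad\text{for dyadic $I$ with $r_2\le|I|\le r_1$.}
\end{equation}
Cut the annulus between $\bdy P'$ and $\bdy P$ along the horizontal segment from a rightmost corner of $P'$ to $\bdy P$. This gives an abstract disk. Triangulate it by joining the center of each fine square to its corners. No interior edge joins two boundary vertices.

Define $u$ on the boundary of this disk as follows. On $\bdy P$ and $\bdy P'$ it is the $m_0$-mass and the $m_1$-mass, respectively, accumulated counterclockwise from the cut. On the two sides of the cut it equals $0$ and $\ell$. For an edge $e$ of the triangulation with midpoint $z$, put $b_e:=r^{-\lambda-3\kappa}v(z,r_2)$. We claim that for any edge path between distinct boundary vertices $x$ and $y$,
\begin{equation}\label{eq-lip}
 |u(x)-u(y)|\le\sum_{e\text{ in the path}}b_e .
\end{equation}
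Let $s\ge r_2$ be the Euclidean diameter of the path. By (W3), the right side is at least $r^{-\lambda-3\kappa+o(1)}v(x,\min\{s,r_1/2\})$. If $s\ge r_1/2$, this exceeds $w(S)\ge\ell$ by \eqref{eq-coarse}. If $s<r_1/2$, then $x$ and $y$ lie on the same coarse segment of the boundary of the cut disk, or on two consecutive ones. The boundary arc between them is then covered by a bounded number of dyadic segments with lengths in $[s,2s]$. So \eqref{eq-lip} follows from \eqref{eq-mass}.

\emph{Step 2: a homeomorphism onto a cylinder.} By \eqref{eq-lip} and McShane's formula, $u$ has an extension to all vertices whose increment $\nabla_eu$ along each edge is at most $b_e$ in absolute value. Take instead the extension which minimizes
\[
 \sum_e\cosh(p\,\nabla_eu/b_e),
\]
where $p$ is large. Each term is then at most $\cosh p$ times the number of edges, so $|\nabla_eu|\le2b_e$ for all $e$. The Euler--Lagrange equation says that $u$ is harmonic for the positive conductances $b_e^{-2}\sinh(t_e)/t_e$, where $t_e=p\nabla_eu/b_e$ and $\sinh(0)/0:=1$.

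Let $u'$ be harmonic for the same conductances, equal to $0$ on $\bdy P$, equal to $1$ on $\bdy P'$, and linear on each side of the cut. By Lemma~\ref{lem-tutte}, the piecewise linear map $(u,u')$ is a homeomorphism onto $[0,\ell]\times[0,1]$. Closing the cut gives a homeomorphism $\Phi$ from the annulus onto $(\R/\ell\Z)\times[0,1]$. It takes each fine segment $e$ to a straight segment of width at most $2b_e$.

\emph{Step 3: the new embedding.} Define $\beta$ by $\beta(u(x))=f(x)$ for $x\in\bdy P$. It is $1$-Lipschitz, by the definition of $m_0$. Apply Lemma~\ref{lem-collar} to the segments $\Phi(e)$, with $\delta$ very small. Since $r_2^{-\lambda}\ge\frac12r^{-\lambda-4\kappa}$, we get
\[
 \len F(\Phi(e))\le Cb_e\le r^{\kappa/2}w(e)
\]
for every fine segment $e$ of the annulus. For $e\subset\bdy P'$ we also get $\len F(\Phi(e))\le Cm_1(e)$.

For $e\subset\bdy P$, the arc $F(\Phi(e))$ is $f(e)$, and we keep $f$ there. Map each other fine segment $e$ onto $F(\Phi(e))$, with length measure proportional to $m_1|_e$ if $e\subset\bdy P'$ and to $\tau_e$ otherwise. Extend to the fine squares and to $P'$. Then (ii) holds.

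The image of a fine square $S'$ in the annulus has perimeter at most $w(S')$ and mass at most $\delta$. The inequality \eqref{eq-tame} for $S'$ holds on $\bdy P$ by hypothesis, on $\bdy P'$ by (ii) and \eqref{eq-average}, and on the other fine segments by \eqref{eq-frostman}. This gives (i).
\end{proof}

\begin{lem}\label{lem-refine}
If $S$ is admissible and $r$ is small enough, then $f$ can be changed in the interior of $S$ so that $S$ is tiled by finitely many admissible dyadic squares with sides in $[r^{1+\eta},r/2]$.
\end{lem}
\begin{proof}
Let $S_*$ be the concentric square of side $r/2$. Apply Lemma~\ref{lem-annulus} with $P=S$, $P'=S_*$ and $\ell=w(S)$. It remains to tile $S_*$ without changing $f$ on $\bdy S_*$.

Let $M$ be the largest power of two with $r/M^{A_0}\ge r_1$, where $A_0$ is from Lemma~\ref{lem-draw}. Then $M$ is comparable to $r^{-\eta_1/A_0}$. By (W4), the interior of $S_*$ contains at least $M^{ad_*-\lambda/4}$ disjoint closed dyadic squares $S_i$ of side $r/M$ with $v(S_i)\ge M^{-a-\lambda/4}v(S)$. These are the cores. Let $K$ be a power of two comparable to $M^{a-\lambda/2}$. Since $d\ge2$ and $ad=ad_*+\lambda/2$,
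\begin{equation}\label{eq-budget}
 K^d=o(M^{ad_*-\lambda/4})\qquad\text{and}\qquad w(S)/K=o(w(S_i)).
\end{equation}
There are at most $M^2$ cores, so in particular $K=o(M)$.

Mark $K$ equally spaced points on $\bdy S_*$, offset from the corners by half a spacing. They lie on the grid of mesh $r/M$. By Lemma~\ref{lem-annulus}(ii), the image of each arc between consecutive marked points has length at most $Cw(S)/K$. Apply Lemma~\ref{lem-collar} to $f(S_*)$, with its boundary parametrized by length, using the top circle and the vertical segments above the marked points. This divides $f(S_*)$ into a ring of $K$ cells with $\|\cdot\|\le Cw(S)/K$ and an inner cell with $\|\cdot\|\le Cw(S)$. Subdivide the inner cell by Lemma~\ref{lem-subdivide}.

The result is a $3$-regular graph which divides $f(S_*)$ into $n\le CK^d$ cells, each with $\|\cdot\|\le Cw(S)/K$. Its only vertices on the boundary are the images of the marked points. By \eqref{eq-budget} there are at least $n$ cores, and we keep $n$ of them.

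Lemma~\ref{lem-draw} gives a drawing of this graph in $S_*$ along coarse segments, with the marked points in place, in which each face $P_i$ contains one core $S_i$ in its interior. Map each interior edge $\Gamma$ of the drawing onto the corresponding arc in $Y$, with length measure proportional to $\tau_\Gamma$, and extend to the faces. By \eqref{eq-average}, Lemma~\ref{lem-annulus} applies to each pair $S_i\subset P_i$, with $\ell=Cw(S)/K$.

After these applications, every fine square outside the cores is admissible. Moreover, $\|f(S_i)\|\le Cw(S)/K\le w(S_i)$ by \eqref{eq-budget}, and \eqref{eq-tame} holds on $\bdy S_i$ by Lemma~\ref{lem-annulus}(ii). So the cores are admissible too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-construct}]
We first choose a homeomorphism $f_0:\Sigma\to Y$ which maps the sides of the unit squares to rectifiable arcs. To do so, start with any homeomorphism and surround the image of each vertex by a small cell. Between these cells, replace the image of each side by a nearby rectifiable arc, which is possible in a length space. Then reconnect the arcs inside the small cells using Lemma~\ref{lem-crosscut}. Parametrize each side so that its length measure is proportional to the average of the $\tau_e$'s over its dyadic subsegments $e$ of some small fixed length.

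Now fix a unit square and let $R_0$ be its image. Choose a dyadic $r_0$ so small that Lemma~\ref{lem-refine} applies to all of its dyadic subsquares of side at most $r_0$. Draw the grid of mesh $r_0$ in $R_0$ by successive rectifiable crosscuts, and parametrize each interior grid segment $e$ according to $\tau_e$. Multiply $D_Y$ by a small constant $t$ and $\nu$ by $t^d$. This affects neither \eqref{eq-nu} nor the constants above, and by \eqref{eq-frostman} it makes every square of the grid admissible.

Apply Lemma~\ref{lem-refine} repeatedly. We get homeomorphisms $f_k$ and nested tilings such that each tile $S$ has the same image at all later stages, and this image has diameter at most $3w(S)$. The sides of the tiles tend to zero uniformly. So does $w(S)$, by (W1). Hence $f_k$ and $f_k^{-1}$ both converge uniformly, and the limit $f$ is a homeomorphism onto $R_0$ which agrees with $f_0$ on the boundary of the unit square.

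Let $T$ be a dyadic subsquare with $|T|\le r_0$ and let $S$ be the smallest tile which contains it. Then $|S|^{1+\eta}\le|T|\le|S|$. By the choice of $\eta$,
\[
 \diam f(T)\le3w(S)\le3|T|^{-2\lambda}v(T).
\]
Undo the rescaling, and carry out this construction in every unit square. Two nearby points $z,z'$ are linked by a bounded number of dyadic squares of side comparable to $|z-z'|$. Since $3\lambda<\ep$, the proposition follows.
\end{proof}

\subsection{LQG as the source}\label{sec-source}

\begin{lem}\label{lem-weight}
Let $\gamma\in(0,2)$. Almost surely, for each $\theta\in(0,1]$, the function $\sigma_r(z)^\theta$ is a weight of dimension $d_\gamma/\theta$.
\end{lem}
\begin{proof}
It suffices to treat $\theta=1$, since $x\mapsto x^\theta$ is subadditive. As $Q>2$, conditions (W1) and (W2) follow from Lemma~\ref{lem-uniform}.

For (W3), we may replace the path by a subpath from $z$ to $\bdy B_{r/2}(z)$ and discard the balls which miss it. If some $r_i\ge r/100$, then the corresponding term alone suffices, by (W2). Otherwise, use Lemma~\ref{lem-uniform}(iii) to surround each ball by a simple loop in $\A_{r_i,2r_i}(z_i)$ of length at most $r_i^{-\ep/2}\sigma_{r_i}(z_i)$. As in \cite[Lemma 3.4]{dg-compare}, pass to a minimal subfamily whose insides cover the path. No two of these insides are nested, so two of the loops meet whenever their insides do. The union of the loops is therefore connected, and it crosses $\A_{r/8,r/4}(z)$. By Lemma~\ref{lem-uniform}(iii), its length is at least $r^{\ep/2}\sigma_r(z)$. This gives (W3).

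For (W4), take $a=\xi(Q-\gamma)$, so that $ad_\gamma=2-\gamma^2/2$. By (W2), it is enough to find the required points in $B_{r/2}(z)$ for dyadic $r$ and $z\in(r/10)\Z^2$. Put $k=\lceil\log^2r^{-1}\rceil$, and place $k$ disjoint balls $B_s(x_j)$ of radius $s=r/(10k)$ in $B_{r/2}(z)$. In these balls, $h$ is the sum of independent zero-boundary GFFs and harmonic functions $\mathfrak h_j$.

Use \eqref{eq-thick} with $b=\gamma$ and $t=r/(Ms)=M^{-1+o(1)}$. For a suitable deterministic $u<1$, each zero-boundary field, rescaled to the unit ball, satisfies \eqref{eq-thick} with probability at least $1/2$. So one of them does, except on an event of probability at most $2^{-k}$. Moreover, $\mathfrak h_j(x_j)=h_s(x_j)$, and the oscillation of $\mathfrak h_j$ on $B_{us}(x_j)$ has a Gaussian tail which does not depend on $s$.

By Borel--Cantelli and Lemma~\ref{lem-uniform}(i), a.s.\ for all small $r$ and all grid points $z$ in a given compact set, some ball satisfies \eqref{eq-thick} and has $\mathfrak h_j=h_r(z)+o(\log M)$ on $B_{us}(x_j)$. The points given by \eqref{eq-thick} then satisfy
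\[
 h_{r/M}(z_i)\ge h_r(z)+(\gamma-2\ep)\log M .
\]
Since $\ep$ is arbitrary, (W4) follows.
\end{proof}

\subsection{LQG as the target}\label{sec-target}

In this subsection $\gamma\in(0,2]$. The proof of the first lemma follows that of \cite[Lemma 3.3]{dg-compare}.

\begin{lem}\label{lem-loops}
Almost surely, $(\C,D_h)$ has short loops, with a deterministic constant $C_0$.
\end{lem}
\begin{proof}
Let $E_r(x)$ be the event that the distance around $\A_{2r,3r}(x)$ is less than $C_0$ times the distance across $\A_{r,2r}(x)$. It is determined by $h|_{\A_{r/2,4r}(x)}$ modulo additive constant. By (F1), its probability is uniformly close to $1$ if $C_0$ is large. Apply (F2) with $A=10$, a union bound, and Borel--Cantelli. Almost surely, for all large $k$ and all $x\in10^{-2k-1}\Z^2\cap B_k(0)$, the event $E_{10^{-j}}(x)$ occurs for some $j\in[k,2k]$.

Given $y\in\C$, take the grid point $x$ nearest to $y$. Let $V$ be the disk bounded by a simple loop of nearly minimal length around $\A_{2r,3r}(x)$, where $r=10^{-j}$. Every path from $y$ to $\bdy V$ crosses $\A_{r,2r}(x)$, so $V$ is as in Definition~\ref{def-loops}.
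\end{proof}

\begin{lem}\label{lem-dim}
Almost surely, $\dim(\C,D_h)=d_\gamma$.
\end{lem}
\begin{proof}
Write $d=d_\gamma$. By \eqref{eq-thick} and Lemma~\ref{lem-uniform}(iii), the dimension is at least $(2-b^2/2)/(\xi(Q-b))$ for each $b\in(0,2)$. This tends to $\gamma/\xi=d$ as $b\uparrow\gamma$. For the upper bound, it suffices by translation invariance to consider $[0,1]^2$.

\emph{Step 1: reduction to counting squares.} For a dyadic square $S\subset[0,1]^2$ with side $s$ and center $z$, let $\ell(S)$ be twice the sum of the distance around $\A_{s,2s}(z)$ and the distance across $\A_{s,8s}(z)$. Let $\pi_S$ be the union of a loop around the first annulus and a path across the second, of total length at most $\ell(S)$. Then $\pi_S$ is connected and meets the corresponding set for the dyadic parent of $S$.

Let $\mathcal S_j:=\{S:\ell(S)\ge e^{-j}\}$ and fix $\ep\in(0,1)$. We will show that a.s.\ for all large $j$,
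\begin{equation}\label{eq-count}
 \#\mathcal S_j\le e^{(d+\ep)j},\ \text{ and each nested chain in $\mathcal S_j$ has at most $e^{\ep j}$ members.}
\end{equation}
Assume this for the moment. Given $x\in[0,1]^2$, consider a full nested sequence of dyadic squares containing $x$, and let $S$ be the term which follows the last one in $\mathcal S_j$. The sum of $\ell$ over $S$ and all later terms is at most
\[
 \sum_{i\ge j}e^{-i}e^{\ep(i+1)}=O(e^{-(1-\ep)j}).
\]
Since $D_h$ is continuous, this bounds the distance from $x$ to each point of $\pi_S$. So $[0,1]^2$ is covered by $4e^{(d+\ep)j}$ balls of radius $O(e^{-(1-\ep)j})$, which proves the lemma.

\emph{Step 2: a change of measure.} Fix $N$ and let $G$ be the event that $B_{10}(0)$ has $D_h$-diameter at most $N$. It suffices to prove \eqref{eq-count} on $G$. Fix $j\ge\max\{1,\log N\}$ and a square $S$ with side $r=2^{-n}$, $n\geq1$, and center $z$. Let $S_0\supset\dots\supset S_n=S$ be its ancestors.

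Let $\widetilde\PP$ be $\PP$ weighted by $e^{\gamma h_r(z)}$ and normalized. Under $\widetilde\PP$, the field is shifted by the continuous function $-\gamma\log\max\{|\cdot-z|,r\}+O(1)$. On the annuli which define $\ell(S_m)$, this shift is $\gamma m\log2+O(1)$. So by (F1) and Weyl scaling, the two distances in $\ell(S_m)$, divided by $\sigma_{2^{-m}}(z)$, have bounded $\widetilde\PP$-moments of all positive and negative orders.

Since $\sigma_r(z)^d=r^{2+\gamma^2/2}e^{\gamma h_r(z)}$, H\"older's inequality shows that every event $F\subset\{S\in\mathcal S_j\}$ satisfies
\begin{equation}\label{eq-tilt}
 \PP[F]\le Cr^2\,\widetilde{\mathbb E}[\sigma_r(z)^{-d}1_F]
 \le Cr^2e^{dj}\,\widetilde{\mathbb E}\big[(\ell(S)/\sigma_r(z))^d1_F\big]
 \le C4^{-n}e^{dj}\,\widetilde\PP[F]^{5/6}.
\end{equation}

Under $\widetilde\PP$ we have $\log\sigma_{2^{-m}}(z)=\xi h_1(z)+W_m+O(1)$ for $m\le n$. Here $W$ is a Gaussian random walk started from $0$ whose steps have mean $-\xi(Q-\gamma)\log2$. This mean is negative if $\gamma<2$ and zero if $\gamma=2$.

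Fix $\zeta\in(0,1/20)$ and put $L:=j+n^\zeta$. Outside an event whose $\widetilde\PP$-probability is $O(ne^{-AL})$ for every $A$, the logarithms of both distances in $\ell(S_m)$ are within $L$ of $W_m$ for all $m\le n$. If this is so and $G$ occurs, then
\begin{equation}\label{eq-strip}
 W_m\le2L\ \text{ for all $m\le n$},\qquad W_m\ge-4L\ \text{ whenever $S_m\in\mathcal S_j$}.
\end{equation}
The first inequality holds because the distances across annuli are at most $N$.

\emph{Step 3: random walk estimates.} The probability that $W$ stays below $2L$ up to time $n$ and $W_n\ge-4L$ is at most $CL^3n^{-3/2}$. For zero drift this is the usual ballot estimate, and for negative drift it follows from the Gaussian tail of $W_n$. Sum \eqref{eq-tilt} over the $4^n$ squares of side $2^{-n}$ to get
\[
 \mathbb E\big[\#\{S\in\mathcal S_j:|S|=2^{-n}\};G\big]\le Ce^{dj}L^{5/2}n^{-5/4}\le Cj^3e^{dj}n^{-9/8}.
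\]
By Markov's inequality and Borel--Cantelli, a.s.\ on $G$, for all large $j$, the first part of \eqref{eq-count} holds and every square in $\mathcal S_j$ has $n\le e^{9dj}$.

Now suppose that $S$ is the smallest member of a chain in $\mathcal S_j$ with more than $L^4$ members. Under \eqref{eq-strip}, the walk visits $[-4L,2L]$ more than $L^4$ times without exceeding $2L$, and $W_n\ge-4L$. This has probability at most $Ce^{-L^2/C}$. For zero drift, this is because after each visit the walk has a uniformly positive chance to exceed $2L$ within $L^2$ steps. For negative drift, it is because $n+1>L^4$ and $W_n\ge-4L$.

By \eqref{eq-tilt}, the expected number of such squares on $G$ is summable over $n$ and $j$. Hence for large $j$, every chain in $\mathcal S_j$ has at most $(j+e^{9d\zeta j})^4$ members. This is less than $e^{\ep j}$ if $\zeta$ is small enough.
\end{proof}

\subsection{Proofs of the main theorems}

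Let $X$ be a $\gamma$-LQG surface with metric $D_X$. We regard $D_X$ as a metric on $\Sigma$, identifying the round sphere with the surface of the cube by radial projection. Put
\[
 v_X(z,r):=D_X\big(B_{r/3}(z),\Sigma\setminus B_{2r/3}(z)\big).
\]

\begin{lem}\label{lem-surfaces}
Almost surely, $X$ has short loops and $\dim X=d_\gamma$. If $\gamma<2$, then a.s.\ $v_X^\theta$ is a weight of dimension $d_\gamma/\theta$ for each $\theta\in(0,1]$.
\end{lem}
\begin{proof}
For $\gamma=0$, the function $v_X$ is comparable to $r$ and everything is immediate, with $a=\theta$. For $X=(\C,D_h)$, Lemma~\ref{lem-uniform}(iii) gives $v_X=r^{o(1)}\sigma_r$, so the assertions are Lemmas~\ref{lem-weight}, \ref{lem-loops} and~\ref{lem-dim}.

Now let $X$ be a quantum sphere. Away from its two marked points, its field can be written as a whole-plane GFF plus a continuous function, since the two fields have the same lateral part \cite[Section 4.5]{dms}. By Weyl scaling, the assertions hold near each unmarked point, with $2C_0$ in place of $C_0$. Here we use that they are local, and that Lemma~\ref{lem-uniform} identifies $v_X$ up to a factor of $r^{o(1)}$ in any bi-Lipschitz chart.

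The metric is conformally covariant \cite{gm-cov}. Given the surface, the marked points are independent samples from its area measure \cite[Proposition A.13]{dms}, and this measure has no atoms. Resampling the marked points therefore shows that the assertions hold near the original ones as well. We conclude by compactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-target}]
This is contained in Lemma~\ref{lem-surfaces}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-general}]
Work on the event of Lemma~\ref{lem-surfaces}, and put $\theta:=\min\{1,d_\gamma/\dim Y\}$.

A locally $\alpha$-H\"older map on a length space is constant if $\alpha>1$. A locally $\alpha$-H\"older homeomorphism from $X$ onto $Y$ forces $\dim Y\le d_\gamma/\alpha$. Hence $\alpha(X,Y)\le\theta$.

Conversely, $v:=v_X^\theta$ is a weight of dimension $d_\gamma/\theta\ge\dim Y$. Let $c$ be as in (W1), let $\ep\in(0,c)$, and let $f$ be given by Proposition~\ref{prop-construct}. For nearby points $z,z'$ with $s=|z-z'|$, we have $v_X(z,s)\le D_X(z,z')$. Therefore
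\[
 D_Y(f(z),f(z'))\le s^{-\ep}v(z,s)\le v(z,s)^{1-\ep/c}\le D_X(z,z')^{\theta(1-\ep/c)} .
\]
Letting $\ep\to0$ gives $\alpha(X,Y)\ge\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Lemma~\ref{lem-surfaces}, a.s.\ $Y$ has short loops and $\dim Y=d_{\gamma'}$. The conclusion of Theorem~\ref{thm-general} holds for all such $Y$ simultaneously, so the coupling plays no role.
\end{proof}

\end{document}
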